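\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{defn}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\Stab}{Stab}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\Br}{Br}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\Db{\mathrm D^{\mathrm b}}\def\pp{\mathbf P^2}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cD{\mathcal D}
\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cH{\mathcal H}
\def\cK{\mathcal K}\def\cO{\mathcal O}\def\cP{\mathcal P}\def\cQ{\mathcal Q}
\def\cS{\mathcal S}\def\cT{\mathcal T}\def\cU{\mathcal U}\def\cV{\mathcal V}
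\def\cW{\mathcal W}\def\fA{\mathfrak A}\def\fB{\mathfrak B}\def\fT{\mathfrak T}
\def\e{\varepsilon}\def\vt{\vartheta}

\title{The Space of Stability Conditions on a Weak del Pezzo Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We prove that the whole space of Bridgeland stability conditions on a smooth complex projective surface with nef and big anticanonical class is contractible. There is no restriction on the degree or on the configuration of $(-2)$-curves.
\end{abstract}

\section*{Introduction}
The stability conditions on a smooth projective variety $X$ form a complex manifold $\Stab(X)$ \cite{Bri07}. Its homotopy type is known in few cases. Li \cite{Li17} proved that the principal component of $\Stab(\pp)$ consists of geometric and algebraic stability conditions and is contractible, and he conjectured that there is no other component. His proof uses the classification of exceptional bundles and stable characters on the plane. We give an argument that needs neither, and that also applies when $\Db(X)$ contains spherical objects.

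\begin{theorem}[Theorem \ref{main}]
Let $X$ be a weak del Pezzo surface, that is, a smooth complex projective surface with $-K_X$ nef and big. Then $\Stab(X)$ is contractible. In particular, it is connected.
\end{theorem}

The statement does not extend to dimension three: Nordskova \cite{Nor} found a weak Fano threefold whose stability manifold has infinitely many components.

\textbf{Rough description of the contraction:} We test a stability condition on stable bundles supported on a smooth anticanonical curve $C$. The Harder--Narasimhan (HN) filtration of a generic such sheaf turns out to come from semiorthogonal decompositions along which the t-structures are glued. This lets us stabilize the sheaf by rotations and by changes of the real part of the central charge. The possible changes form convex sets, so they can be made in families. Two linear flows then lead to a large volume region. This region is the product of a Euclidean space with the normalized stability manifolds of the Kleinian singularities of the anticanonical model, which we treat by induction on the Dynkin diagram.

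\textbf{Related works:} Fan, Li, Liu and Qiu \cite{FLLQ} contract the principal component for $\pp$ using the global dimension function. The geometric chamber of any surface is contractible \cite{Rek}. The whole space is known to be contractible for surfaces with finite Albanese map \cite{FLZ}, for certain fibrations over curves of positive genus \cite{DV}, and for K3 surfaces of Picard rank one \cite{BB,Ouc}.

The idea of reducing the width of a test object comes from \cite{BB}. The convexity used in Section 1 underlies Li's real reduction \cite{Li25}. Restricting semiorthogonal decompositions to an anticanonical curve is the method of Pirozhkov \cite{Pir}, building on \cite{Add}; see also \cite{BBG}. Gluing of stability conditions is due to \cite{CP}. In type $A$, the local Theorem \ref{local} is due to Ishii, Ueda and Uehara \cite{IUU}, and its finite-type analogue is treated in \cite{BT,HW}. We need all affine types, so we include a proof, which rests on \cite{Shi,PS}.

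\textbf{Open questions:} We do not know whether $\Stab(X)$ is contractible for every rational surface. Our proof uses both that $C$ moves in a pencil and that $C^2>0$.

\section*{Notations}
Throughout, $X$ is a weak del Pezzo surface of degree $d=K_X^2$. Stability conditions $\sigma=(Z,\cP)$ satisfy the support property for the full Grothendieck group, on which we fix a Euclidean norm. The letters $c,c'$ denote positive constants that may change from line to line.

\medskip\noindent
\begin{tabular}{p{.2\textwidth}p{.72\textwidth}}\hline
$\delta$ & the class of a point\\
$\rho,\ \eta$ & the real and imaginary parts of $Z$\\
$\rho^\gamma$ & $\sin(\pi\gamma)\rho-\cos(\pi\gamma)\eta$, which equals $|Z|\sin\pi(\gamma-\phi)$ on $\cP(\phi)$\\
$\cH$ & the heart $\cP((0,1])$\\
$m,\ \phi^\pm$ & the mass and the extreme HN phases\\
$N_{>\gamma},\ N_{\le\gamma}$ & HN truncations of $N$\\
general phase & a phase $\phi$ such that all classes in $\cP(\phi)$ are proportional\\ \hline
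\end{tabular}

\section{Real deformations of stability conditions}
\subsection{Review: Families and deformations}
\begin{itemize}
\item[(F1)] Let $\fA$ be a family of objects parametrized by a variety. Since $X$ has a full exceptional collection, its members are extensions of boundedly many objects from a finite list. Their phases and masses are therefore bounded \cite[Prop.~3.3]{Ike}, and their HN factors have finitely many classes. So the extreme phases $\phi^\pm(\fA)$ are attained and are continuous in $\sigma$.
\item[(F2)] If one member of a family over a smooth base lies in $\cP(\phi)$, then for any $\e>0$ the members in some Zariski neighbourhood lie in $\cP((\phi-\e,\phi+\e))$. This is the open heart property of \cite{AP}, applied to nearby rational stability conditions.
\item[(F3)] Stability is an open condition on $\sigma$, also for a family of objects of one primitive class. The HN factors of a fixed $\sigma$-semistable object for a nearby $\sigma'$ are $\sigma$-semistable subquotients of it \cite[\S9]{Bri08}.
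\item[(F4)] A path of central charges lifts to $\Stab(X)$ as long as the constant in the support property stays bounded \cite{Bri07,Bay}.
\end{itemize}

\subsection{Leaves}
Let $\Phi(\sigma)$ be the set of real linear forms $\rho'$ such that $\rho'\ge cm$ on $\cP((-\e,\e))$ for some $c,\e>0$. It is an open convex cone containing $\rho$.

\begin{lemma}\label{leaf}
Along a path in $\Stab(X)$ with constant $\eta$, the data $\cH$, $\cP(1)$ and $\Phi$ are constant. For $\rho'\in\Phi(\sigma)$, the segment from $Z$ to $\rho'+i\eta$ lifts to a path starting at $\sigma$.
\end{lemma}
\begin{proof}
No phase can cross an integer, so $\cH$ and $\cP(1)$ are constant. Let $\sigma'$ be close to $\sigma$ and let $\e$ be small. Subobjects of an object of $\cP((0,\e))$ satisfy $\rho'\ge m/2$ and $\eta\le\pi\e m$, and similarly for quotients near phase $1$. Hence $\cP((-\e,\e))\subset\cP'((-3\e,3\e))$, and conversely. So $\Phi$ is constant.

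On the segment we have $\rho_t\ge cm$ on $\cP((-\e,\e))$, with $c,\e$ independent of $t$. Let $N\in\cH$ be $\sigma_t$-semistable, and truncate it with respect to $\sigma$. Semistability bounds both $-\rho_t(N_{>1-\e})$ and $\rho_t(N_{<\e})$ by $|Z_t(N)|$. The remaining factors have mass at most $\eta(N)/\sin\pi\e$. Thus $m_\sigma(N)\le c'|Z_t(N)|$, and (F4) applies.
\end{proof}

We call the resulting copy of $\Phi(\sigma)$ the \emph{leaf} of $\sigma$. At a very general point of a leaf, all non-integral phases are general. We say that $\sigma$ \emph{separates} two families $(\fA,\fB)$ if $\phi^+(\fA)<\gamma<\phi^-(\fB)$ for some $\gamma\in(0,1)$.

\begin{lemma}\label{homotopy}
Let $f$ be a map from a sphere to $\Stab(X)$. If every leaf meeting its image contains a point separating $(\fA,\fB)$, then $f$ is homotopic to a map all of whose values separate $(\fA,\fB)$.
\end{lemma}
\begin{proof}
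Adding a multiple of $\eta$ to the real part, we may take $\gamma=\frac12$. Within a leaf, separation then says that $\rho'>0$ on nonzero subobjects of $H^0_\cH(A)$ and $\rho'<0$ on nonzero quotients of $H^0_\cH(B)$, for $A\in\fA$ and $B\in\fB$. This is a convex condition. A form $\rho'$ that works at $f(s)$ also works near $s$, since lifting a segment and separating are open conditions. Combine these forms by a partition of unity and follow the segments.
\end{proof}

\section{Glued stability conditions}
\subsection{Review: The anticanonical curve}
Fix a pencil in $|-K_X|$ with smooth general member $C_t$, and a tilting bundle on $X$ \cite{HP}. Let $k\subset\C$ be a countable algebraically closed field over which they are defined. Let $\iota:C=C_t\to X$ with $t$ transcendental over $k$, and write $\bar N=L\iota^*N$. Serre and Grothendieck duality give
\begin{gather}
\RHom(N',N)^*[-2]\to\RHom(N,N')\to\RHom(\bar N,\bar N'),\label{cy}\\
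\RHom(\iota_*U,N)=\RHom(U(-C)[1],\bar N).\label{adj}
\end{gather}
We write $\vt$ for phases on $C$ with respect to $-\deg+i\rk$. Every object $U$ of $\Db(C)$ is a direct sum of semistable ones, and $U>\theta$ means that all these have phase $>\theta$. If $U,U'$ are semistable and $0<\vt(U')-\vt(U)<1$, then $\RHom(U,U')$ is nonzero and sits in degree $0$. Stable objects of a given phase $\theta$ are mutually orthogonal and are classified by their determinants. Hence $U>\theta$ if and only if $\Hom^{\le0}(U,F)=0$ for all stable $F$ of phase $\theta$, and dually for $U<\theta$.

Call a line bundle on $C$ \emph{generic} if it is not defined over $\overline{k(t)}$. All but countably many line bundles are generic. Genericity is preserved by nonzero powers and by twisting with $\Pic X$.

\begin{lemma}\label{generic}
If $\dim\Ext^1(A,A)\le1$, then no HN factor of $\bar A$ has generic determinant.
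\end{lemma}
\begin{proof}
Represent $A$ by a complex of projectives over the tilting algebra, that is, by a point of a $k$-scheme of differentials. The normal space to its orbit under change of basis is $\Ext^1(A,A)$. So the orbit has codimension at most one in its $k$-closure. By Rosenlicht's theorem, $A$ is defined over an algebraically closed field $k'$ of transcendence degree at most one over $k$.

If $t\in k'$, then $k'=\overline{k(t)}$ and we are done. Otherwise the HN factors of $\bar A$ are defined over $k'(t)$. Their determinants extend to the rational surface over $k'$ that resolves the pencil, and all line bundles on that surface are defined over $k$.
\end{proof}

\subsection{Cuts of test sheaves}
Fix a rank $r>0$ and a degree $e$ coprime to it. Let $V_p$ be the stable bundle of rank $r$ with determinant $p\in\Pic^eC$. Put
\[T_p=\iota_*V_p,\qquad \fT=\{T_p\},\qquad \tau=\vt(V_p),\qquad\tau'=\vt(V_p(-C)).\]
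Then $0<\tau'<\tau<1$. The letter $g$ always denotes a generic $p$.

\begin{defn}
A \emph{cut} of $T=\iota_*V$ is a triangle $A\to T\to B$ with $\Hom^{\le0}(A,B)=0$. Its \emph{trace} is $F=\mathrm{Cone}(\bar A\to V)$.
\end{defn}

Let $\mathsf S$ be the Serre functor. The octahedra for $A\to\iota_*\bar A\to T$ and $\bar A\to\bar T\to V$ give triangles
\begin{equation}\label{oct}
B\to\iota_*F\to\mathsf SA,\qquad V(-C)[1]\to\bar B\to F.
\end{equation}

\begin{lemma}\label{key}
For every cut, either $F$ is stable and $\RHom(A,B)=0$, or $F=0$ and $\RHom(A,B)=\C[-1]$.
\end{lemma}
\begin{proof}
Put $R=\RHom(A,B)$, which lives in degrees $\ge1$. Let $\Gamma$ be the fibre of the composite
\[\RHom(V,F)\to\RHom(A,\iota_*F)\to\RHom(A,\mathsf SA).\]
The map $\iota_*F\to\mathsf SA$ factors through $\iota_*\bar A[1]=\iota_*\iota^!\mathsf SA$. So this composite equals
\[\RHom(V,F)\to\RHom(V,\bar A[1])=\RHom(T,\mathsf SA)\to\RHom(A,\mathsf SA).\]
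The two factorizations give triangles
\[\RHom(F,F)\to\Gamma\to R,\qquad\RHom(V,V)\to\Gamma\to R^*.\]
By the first, $H^j\Gamma=\Hom^j(F,F)$ for $j\le0$. By the second, $\Hom(F,F)$ is a quotient of $\Hom(V,V)=\C$. If $F\ne0$, it is therefore a shift of a simple sheaf. Then $H^{<0}\Gamma=0$ and $H^0\Gamma=\C$, which forces $R^*=0$. If $F=0$, the second triangle gives $R^*=\C[1]$.
\end{proof}

For a cut of $T_g$, the determinant of $F$ is generic, so $F\neq0$. We call $\theta=\vt(F)$ the \emph{phase} of the cut.

\begin{lemma}\label{nested}
Every cut of $T_g$ has phase $\theta\ge\tau$. If two cuts of $T_g$ satisfy $\Hom(A',B'')=0$ and $\theta'\ge\tau+1$, then $\theta''\ge\tau+1$.
\end{lemma}
\begin{proof}
We claim that $u:V\to F$ vanishes exactly when $\theta\ge\tau+1$. If $\theta\ge\tau+1$ and $u\ne0$, then $F\cong V[1]$, so $g^2=\det\bar A$ is not generic, a contradiction. If $\theta<\tau+1$ and $u=0$, then $V$ is an HN factor of $\bar A=V\oplus F[-1]$, while
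\[\Ext^1(A,A)=\Ext^1(\bar A,V)=\C\oplus\Hom(F,V[2])=\C.\]
This contradicts Lemma \ref{generic}. The claim implies $\theta\ge\tau$. Finally, $A'\to T$ factors through $A''$, so a splitting of $\bar A'\to V$ also splits $\bar A''\to V$.
\end{proof}

Let $\mathbb D=R\mathcal Hom(-,\cO_X)[1]$, and define the \emph{dual} of $\sigma$ by $\cP^\vee(\phi)=\mathbb D\cP(-\phi)$. Duality preserves leaves and cuts. It replaces $V$ by $V^\vee(C)$ and, by \eqref{oct}, $F$ by $F^\vee[2]$. So it replaces $(\tau,\theta)$ by $(1-\tau',3-\theta)$.

\subsection{Semiorthogonal decompositions}
Let $\Db(X)=\langle\cD_2,\cD_1\rangle$ with $\RHom(\cD_1,\cD_2)=0$, and write $N_1\to N\to N_2$ for the decomposition of an object. We get cuts $A_p\to T_p\to B_p$, which form a family \cite{Kuz}. By Lemma \ref{key}, their traces $F_p$ are stable, so they have a common phase $\theta$. As $\det F_p=p\otimes\det\bar A_p^{-1}$, they run through all stable objects of that phase. By \eqref{oct},
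\begin{equation}\label{rep}
\Hom^j(N,B_p)=\Hom^j(\bar N_2,F_p),\qquad\Hom^j(A_p,N)=\Hom^{j+1}(F_p,\bar N_1).
\end{equation}

\begin{defn}
A nonempty interval $[a,b)$ is a \emph{window} for the decomposition if $B_p\in\cP(\le a)$ and $A_p\in\cP(\ge b-1)$ for all $p$, and $A_g\in\cP(\ge b)$ for all generic $g$.
\end{defn}

\begin{lemma}\label{glue}
Let $\psi$ lie in a window. Then
\begin{equation}\label{bounds}
\bar N_2>\theta\ \text{ for }N\in\cP(>\psi),\qquad\bar N'_1\le\theta-1\ \text{ for }N'\in\cP(\le\psi).
\end{equation}
Both projections preserve $\cP(>\psi)$ and $\cP(\le\psi)$. In particular, each $\cD_i$ meets $\cP((\psi-1,\psi])$ in a Serre subcategory, and contains the stable factors of its objects.
\end{lemma}
\begin{proof}
Formula \eqref{rep} for all $p$ gives $\bar N_2>\theta$ and $\bar N_1'<\theta$. Since $\Hom(A_g,N')=0$, no summand of $\bar N_1'$ has phase in $(\theta-1,\theta)$. This proves \eqref{bounds}.

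By \eqref{cy}, $\Hom^{\le1}(N_2,N_1')=\Hom^{\le1}(\bar N_2,\bar N_1')=0$. So any pair of maps $N_i\to N_i'$ extends to a map $N\to N'$, which must vanish. Thus $\Hom(N_i,N_j')=0$ for all $i,j$, and this for all $N,N'$ as in \eqref{bounds}. The remaining assertions follow.
\end{proof}

\begin{lemma}\label{top}
Consider a decomposition with a window. Let $\phi=\phi^+(B_p)$ be general, and suppose $B_q\in\cP(<\phi+1)$ for all $q$. Let $E$ be stable of phase $\phi$ with $\Hom(E,B_p)\ne0$. Then one of the following holds.
\begin{enumerate}
\item[(a)] $E$ is exceptional, $\bar E$ is stable of phase in $(\theta-1,\theta]$, and every object of $\cD_2\cap\cP(\phi)$ is a sum of copies of $E$.
\item[(b)] $\bar E\ge\theta$, and $T_p$ has a cut $(A',B')$ with $B'\in\cD_2$ and $A_2'\in\cP(\phi)$ whose trace is stable of phase $\ge\theta+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{rep}, all objects of $\cD_2\cap\cP(\phi)$ have restriction $>\theta-1$. Let $M$ be the largest subobject of the top HN factor of $B_p$ that is an iterated self-extension of $E$. The extreme phases of $\bar M$ and $\bar E$ agree. The object $B'=\mathrm{Cone}(M\to B_p)$ defines a cut with trace $F'=\mathrm{Cone}(\bar M\to F_p)$. If $F'$ is stable of phase $\ge\theta+1$, we are in case (b).

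Otherwise $\bar M\le\theta$, and we claim that
\[\chi(M,M)=\chi(\bar M,F_p)-\chi(A',B')\]
is positive. If $F'=0$, it equals $1$ by Lemma \ref{key}. If $F'\ne0$, it equals $\chi(F'[-1],F_p)$, so we must exclude $\vt(F')\le\theta$. In that case $F_p\to F'$ is invertible or zero. The first contradicts $\Hom(\bar M,F_p)\ne0$, and the second contradicts $\bar M>\theta-1$.

Let $E'\in\cD_2\cap\cP(\phi)$ be stable. Then $\Hom^{<0}(\bar E',\bar E)=0$, and $\Hom(E',E)$ injects into $\Hom(\bar E',\bar E)$. So \eqref{cy} gives $\Ext^{\ge2}(E,E')=0$. Since $\phi$ is general, $\chi(E,E')>0$. Hence $E'=E$ and $\Ext^1(E,E)=0$. By \eqref{cy} again, $\bar E$ is simple.
\end{proof}

\begin{prop}\label{sod}
Let $\psi'\le\psi$, and suppose that all phases in $(\psi,\phi^+(\fT)]$ and in $[\phi^-(\fT),\psi')$ are general. After possibly passing to the dual and replacing $\psi$ by $-\psi'$, there is a decomposition with $\theta<\tau+1$ and a window $[a,b)\ni\psi$.

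If $T_g$ has an HN factor of phase $b$, then this factor is a sum of copies of a stable object $E$ with $\bar E$ stable, and $A_p\in\cP(>b-1)$ for all $p$. Only finitely many values of $b$ occur as $\psi,\psi'$ vary.
\end{prop}
\begin{proof}
Start with $\cD_1=0$ and $b=\infty$. At each stage put $a=\max_p\phi^+(B_p)$. If $a>\psi$, apply Lemma \ref{top} with $\phi=a$.

In case (a), move $E$ from $\cD_2$ to $\cD_1$. By \eqref{rep}, $\RHom(E,B_p)$ sits in degree $0$ unless $\bar E\cong F_p$, when it sits in degrees $0$ and $1$. The latter never happens for generic $p$, and it happens for no $p$ if $\Hom(E,B_g)\ne0$. The new $B_p$ is the cone of $\RHom(E,B_p)\otimes E\to B_p$. It lies in $\cP(\le a)$ and receives no map from $E$, so it lies in $\cP(<a)$. We obtain a window with right endpoint $a$ and with the stated properties. This step does not depend on $\psi$, and it occurs at most $\rk K_0(X)$ times.

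If the process ends with $a\le\psi$ and $\theta<\tau+1$, we are done. Otherwise we claim:

\smallskip
$(*)$ for all but countably many $g$, some cut of $T_g$ has $A'\in\cP(>\psi)$ and phase $\ge\tau+1$.
\smallskip

This is clear if $a\le\psi$ and $\theta\ge\tau+1$. The remaining possibility is case (b). There $\RHom(A',B')=0$, so the cut deforms with $T_p$ over an \'etale neighbourhood of $p$, the obstructions lying in $\Ext^1(A',B')$. Near $p$ it remains a cut with $B'\in\cD_2$ and with the same phase. Its component $A'_2$ stays in $\cP(>\psi)$ by (F2), and $A'_1=A_g$. As $\theta\ge\tau$, this proves $(*)$.

If the dual process also failed, $T_g$ would have a cut with $B''\in\cP(<\psi')$ and phase $\le\tau'+1$. Together with $(*)$, this contradicts Lemma \ref{nested}.
\end{proof}

\begin{cor}\label{spread}
Let $N$ be stable for some $\sigma$, with $\bar N\ne0$. The extreme phases of $\bar N$ satisfy $\vt^+-\vt^-<1$, unless $\vt^-=\vt^+-1$ is an integer.
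\end{cor}
\begin{proof}
Suppose not. After shifting $N$, we can choose $V$ with $\vt^-<\tau$ and $\tau'+1<\vt^+$. These conditions are self-dual. Perturb $\sigma$ so that all phases are general, and apply Proposition \ref{sod} with $\psi=\psi'=\phi(N)$. Being simple in $\cP((\psi-1,\psi])$, the object $N$ lies in $\cD_1$ or $\cD_2$.

In the first case $\bar N\le\theta-1<\tau$, a contradiction. In the second, $\theta-1<\vt^-<\tau\le\theta$. So $\Hom(N,B_g)\ne0$, and $\bar N$ is stable by Lemma \ref{top}, again a contradiction.
\end{proof}

\section{Stability conditions near the $(-2)$-curves}
\subsection{Review: Kleinian resolutions}
Let $Y$ be the minimal resolution of a complete Kleinian singularity. Then $\Db(Y)=\Db(\mathrm{mod}\,\Lambda)$ for a completed affine preprojective algebra $\Lambda$. The objects supported on the exceptional fibre form a $2$-Calabi--Yau category $\cK$, with heart $\cA$ the modules of finite length. Its Grothendieck group is the affine root lattice. Let $\Br$ be the group generated by the spherical twists in the simple modules, and put
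\[\mathsf M=\{Z:\ Z(\delta)=i,\ Z(\alpha)\ne0\text{ for all real roots }\alpha\}.\]
For a real linear form $\ell$, let $\cT_\ell\subset\cA$ consist of the objects whose nonzero quotients have $\ell<0$. Let $\cF_\ell$ consist of those whose nonzero subobjects have $\ell>0$. Let $\cW_\ell$ consist of those with $\ell=0$ whose subobjects have $\ell\ge0$. Every object is filtered by these three classes. We use the following results.
\begin{itemize}
\item[(K1)] Let $\cS^0$ be the component of $\{\sigma\in\Stab(\cK):Z(\delta)=i\}$ containing the points with heart $\cA$. It is a covering of $\mathsf M$. Its hearts are $\Br$-translates of $\cA$, and crossing the wall $\eta(S)=0$ of a simple object $S$ applies the twist in $S$ or its inverse \cite{Bri09}. Its universal cover $\cS$ is contractible \cite{PS}.
\item[(K2)] For every torsion pair $(\cT,\cF)$ in $\cA$, some $\ell\ne0$ is $\le0$ on $\cT$ and $\ge0$ on $\cF$ \cite{Shi}. If some $\ell$ with $\ell(\delta)>0$ is $\le0$ on $\cT$, then the pair is reached by finitely many simple tilts, and equals $(\cT_{\ell'},\cF_{\ell'})$ with $\ell'(\delta)>0$. The dual statement holds for $\cF$.
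\item[(K3)] Let $\ell\ne0$ and $\ell(\delta)=0$. Up to $\Br$, we have $\ell=L\cdot c_1$ with $L$ nef, and $\cB=\langle\cF_\ell,\cW_\ell,\cT_\ell[-1]\rangle$ is the perverse heart for the contraction $Y\to Y'$ defined by $L$ \cite{Shi}. Its objects are modules over a sheaf of algebras $\Lambda'$ on $Y'$ \cite{VdB}. Those of finite support form $\cW_\ell$, and those in $\cF_\ell$ or $\cT_\ell[-1]$ are pure of dimension one.
\end{itemize}

\subsection{Reducing the amplitude}
For $E\in\Db(Y)$ and integers $a<b$, let $\Omega(a,b)\subset\cS$ be the set where $\Hom(E,\cP(\phi))=0$ for all $\phi\notin(a,b)$. It is a union of leaves. It is open, because phases accumulate only at $\frac12+\Z$. At its points, $E$ is a complex of projectives in degrees $[1-b,-a]$ with respect to $\cH$. We then say that $E$ has \emph{amplitude} in $[a,b-1]$. At a point of $Y$, amplitude refers in the same way to the minimal free complex.

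\begin{prop}\label{amplitude}
Suppose that $E$ has support $Y$, and that $\Ext^j(E,E)$ has no nonzero submodule of finite length for $j>0$. Let $[a_0,b_0-1]$ be the smallest interval containing the amplitudes of $E$ at all points off the exceptional fibre. Then $\Omega(a,b)$ is nonempty and connected whenever $(a,b)\supset(a_0,b_0)$.
\end{prop}
\begin{proof}
All other $\Omega(a,b)$ are empty. Let $(a,b)\supsetneq(a_0,b_0)$. Then $\Ext^{b-a-1}(E,E)$ has finite length, so it vanishes.

We use induction on the number of exceptional curves, starting with a smooth germ, for which $\cS$ is a point. In that case the vanishing shows that the minimal complex cannot be longer than $[a_0,b_0-1]$, as required.

In general, put $\Omega^-=\Omega(a+1,b)\cup\Omega(a,b-1)$. It suffices to prove that $\pi_0\Omega^-\to\pi_0\Omega(a,b)$ is bijective. Indeed, by induction on $b-a$, all maps $\pi_0\Omega(a_0,b_0)\to\pi_0\Omega(a,b)$ are then bijective, and these open sets exhaust the connected space $\cS$. We will attach a component $r(\sigma)$ of $\Omega^-$ to each $\sigma\in\Omega(a,b)$.

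\medskip
\emph{Step 1: a cone of linear forms.} Let $\cT^-\subset\cH$ be the torsion class generated by $\cP(1)$ and the finite length quotients of the module $H^{-a}(E)$. Let $\cT^+=\{N\in\cH:\Hom^{b-1}(E,N)=0\}$. The functor $\Hom^{b-1}(E,-)$ is right exact on modules. It kills $\cP(1)$, and it kills $H^{-a}(E)$ by the vanishing above. So $\cT^-\subset\cT^+$.

Let $\Theta$ be the convex cone of forms that are $\le0$ on $\cT^-$ and $\ge0$ on $(\cT^+)^\perp$. Let $\Theta_\pm$ consist of those with $\pm\ell(\delta)>0$ for which both inequalities are strict on nonzero objects. Let $\Theta_0$ consist of the nonzero $\ell\in\Theta$ with $\ell(\delta)=0$. By (K2), $\Theta\ne0$, and $\Theta_\pm$ is nonempty as soon as some $\ell\in\Theta$ has $\pm\ell(\delta)>0$.

\medskip
\emph{Step 2: the case $\ell\in\Theta_\pm$.} For the stability function $\ell+i\eta$ on $\cH$, the object $E$ maps only to phases in $(a+\frac12,b-\frac12)$. Move $\rho$ linearly to $\ell-\ell(\delta)\eta$, and then move $\eta$ linearly to $\ell/\ell(\delta)$. Up to scaling and motion in leaves, the second leg rotates $\ell+i\eta$ by a quarter turn. So this path stays in $\Omega(a,b)$ and ends in $\Omega^-$. Let $r(\sigma,\ell)$ be the component of its endpoint.

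\medskip
\emph{Step 3: the case $\ell\in\Theta_0$.} Use (K3), taking $L$ integral without changing $Y'$. Let $Y_j$ be the resolutions of the completed singularities of $Y'$. Let $U_\ell\subset\mathsf M$ be the set where $\rho(\alpha)\ell(\alpha)>0$ for all roots with $\ell(\alpha)\neq0$. Restriction $U_\ell\to\prod\mathsf M_j$ is surjective with convex fibres. So the universal cover $\cC$ of $U_\ell$ maps onto $\prod\cS_j$ with convex fibres. Map $\cC$ to $\cS$, using the base point $(\cH,\ell+\e\rho+i\eta)$ in the leaf of $\sigma$. Intersections with $\cC$ will mean preimages. We claim:
\begin{center}
$\cC\cap\Omega(a,b)$ and $\cC\cap\Omega^-$ are nonempty and connected.
\end{center}
The second set then defines $r(\sigma,\ell)$.

Call a point \emph{regular} if $\eta$ vanishes on no root. A point lies in $\Omega(I)$ exactly when all nearby regular points do, so we may compute at regular points. Within $\cC$, the tilt $\cB$ changes only at walls with $\ell(S)=0$. There it changes by a twist in $S\in\cW_\ell$, which is supported on the contracted curves. Thus the description in (K3) holds throughout $\cC$, and $\cW_\ell$ induces the hearts of the corresponding points of the $\cS_j$.

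For pure $G\in\cB$, put $\cE^k=\mathcal Ext^k_{\Lambda'}(E,G)$. There are exact sequences
\[0\to H^1(\cE^{k-1})\to\Hom^k(E,G)\to H^0(\cE^k)\to0.\]
At the base point, $\cE^k=0$ for $k\notin[a,b-1]$. For $t\gg0$ we have $G\otimes L^t\in\cF_\ell$ and $G\otimes L^{-t}[1]\in\cT_\ell$. Since $\ell\in\Theta$, it follows that $H^0(\cE^a\otimes L^t)=0$ and $H^1(\cE^{b-1}\otimes L^{-t})=0$. Hence $E$ has amplitude in $[a+1,b-2]$ at the generic points of the uncontracted curves.

The hypothesis on $\Ext^j(E,E)$ passes to the completion at any closed point of $Y'$. Indeed, $\Ext^j(E,E)$ surjects onto $H^0(\mathcal Ext^j_{\Lambda'}(E,E))$ with kernel of finite length. So the induction hypothesis applies, at the $Y_j$ and at the smooth points of $Y'$, to any interval $I$ containing $(a_0,b_0)$ and $(a+1,b-1)$. The preimage $\cC(I)\subset\cC$ of $\prod\Omega_j(I)$ is therefore nonempty and connected. It contains $\cC\cap\Omega(I)$.

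On $\cC(a,b)$, the sheaf $\cE^a$ is pure and generically zero, so it vanishes, and $\cE^{b-1}$ has finite support. Hence
\begin{equation}\label{pure}
\Hom^k(E,G)=0\quad\text{for pure }G\text{ and }k\notin[a+1,b-1].
\end{equation}
It follows that $\cC\cap\Omega(a,b)=\cC(a,b)$.

Suppose $b>b_0$. By \eqref{pure}, a regular point of $\cC(a,b-1)$ lies in $\Omega(a,b-1)$ exactly when $\Hom^{b-1}(E,G)=H^1(\cE^{b-2})$ vanishes for all $G\in\cF_\ell$. The flow $\eta\mapsto\eta-t\ell$ fixes $\cB$ and shrinks $\cF_\ell$, so it preserves this condition. For integral $t$ it replaces $\cH$ by $\cH\otimes L^t$. Serre vanishing, applied to the simple objects of finitely many hearts, shows that it moves every compact subset of $\cC(a,b-1)$ into $\Omega(a,b-1)$. So $\cC\cap\Omega(a,b-1)$ is nonempty and connected. If $a<a_0$, the same holds for $(a+1,b)$, using the opposite flow and the purity of $\cE^{a+1}$.

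It remains to show that these two sets meet when $a<a_0$ and $b>b_0$. Take a regular point of $\cC(a+1,b-1)\cap\Omega(a,b-1)$, and apply Step 1 to it, for the interval $(a,b-1)$. The module $H^{-a}(E)$ has finite length and lies in $\cT_\ell$. So $\ell+\e\eta\le0$ on $\cT^-$, and by (K2) we have $\cT^-=\cT_{\ell'}$ with $\ell'\in\Theta_+$. The path of Step 2 for $\ell'$ ends in $\Omega(a+1,b-1)$. Along it $\cP(1)\subset\cT^-\subset\cT_\ell$, so we can replace the real part by $\ell$ without changing leaves. The new path lies in $\cC$. This proves the claim.

\medskip
\emph{Step 4: independence of choices.} The component $r(\sigma,\ell)$ is constant on each of the convex sets $\Theta_\pm$. If $\ell'$ is close to $\ell\in\Theta_0$, then $r(\sigma,\ell')=r(\sigma,\ell)$, because $U_\ell$ contains $U_{\ell'}$ or the second leg for $\ell'$, respectively.

If $\Theta_+$ or $\Theta_-$ is nonempty, its closure contains $\Theta_0$. If both are nonempty, so is $\Theta_0$. If both are empty, then $\Theta_0=\Theta\setminus0$ is connected unless $\Theta$ is a line $\R\ell$. In that case $\ell$ kills all composition factors of $\cT^-$. The form equal to $0$ on these and to $1$ on the other simple objects then lies in $\Theta$ and is positive on $\delta$, a contradiction. So $r(\sigma)$ is well defined, and it lies in the component of $\sigma$ in $\Omega(a,b)$.

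A form $\ell$ that serves for $\sigma$ also serves for nearby regular points and gives the same component. This follows from openness in Step 2 and from \eqref{pure} in Step 3. So $r$ is locally constant. If $\sigma\in\Omega^-$, the choice $\ell=\pm\eta+\e\rho$ shows that $r(\sigma)$ contains $\sigma$. Thus $r$ is the required inverse.
\end{proof}

\begin{theorem}\label{local}
The space $\cS^0$ is contractible, and every $\sigma\in\Stab(\cK)$ with $Z(\delta)=i$ is an even shift of a point of $\cS^0$.
\end{theorem}
\begin{proof}
For $E=\Lambda$, the set $\Omega(0,1)$ is the preimage of the convex set of regular points with heart $\cA$. It is connected, so $\cS=\cS^0$.

Let $\sigma$ be arbitrary. Its stable classes are real roots or multiples of $\delta$, so their phases do not accumulate at $\Z$. Hence $\cH$ has finite length, with finitely many simple objects $S_k$. Following \cite{Ric}, put $I_0=\bigoplus S_k$ and
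\[I_{n+1}=\mathrm{Cone}\Big(\bigoplus_{k,\ j>0}\Hom^j(S_k,I_n)\otimes S_k[-j]\to I_n\Big).\]
The homotopy colimit $I$ satisfies $\RHom(S_k,I)=\C$, and therefore $\Ext^{>0}(I,I)=0$. Its minimal injective resolution is a bounded complex of finite sums of injective hulls of simple modules. By local duality there is $E\in\Db(Y)$ with $\RHom(E,S_k)=\C$ and $\Ext^{>0}(E,E)=0$.

Off the exceptional fibre, $E$ is thus a shifted vector bundle. This bundle is nonzero, since otherwise $\Ext^2(E,E)\ne0$. By Proposition \ref{amplitude}, some $\Omega(a,a+1)$ is nonempty. So $\cH$ contains, and hence equals, a $\Br$-translate of $\cA[a]$. Finally, $a$ is even because $Z(\delta)=i$.
\end{proof}

\section{Deformation to large volume and contractibility}
\subsection{Stabilizing the test sheaves}
From now on $V_p$ has rank $2$ and degree $1$. Thus $\tau'<\frac12<\tau$, and $[T_p]$ is primitive.

\begin{prop}\label{wide}
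Let $n\ge1$ and $\fT\subset\cP((0,n+1))$. Then some point of the leaf of $\sigma$ separates $(\fT[-n],\fT)$.
\end{prop}
\begin{proof}
The statement is self-dual up to shift. Take $\sigma$ very general in its leaf, and apply Proposition \ref{sod} with $\psi=n$ and $\psi'=1$. The projections are then exact on $\cH$, and on $\cP((\e-1,\e])$ for small $\e$. Choose $0<\gamma<\min(1,\phi^-(\fT))$, and put $w(N)=\rho^\gamma(N_2)$. If $N\in\cP((-\e,\e))$, its quotient $N_2$ lies in $\cP((-\e,\e])$, so $w(N)\ge0$. Hence $\rho+sw\in\Phi(\sigma)$ for all $s\ge0$.

The object $H^{-n}_\cH(T_p)$ and its subobjects lie in $\cD_1$, so their phases do not depend on $s$. Let $Q$ be a nonzero quotient of $H^0_\cH(T_p)$. If $Q\in\cD_1$, then $\bar Q\le\theta-1<\tau'+1$ by \eqref{bounds}, and \eqref{adj} gives $\Hom(T_p,Q)=0$, which is absurd. So $Q_2$ is a nonzero quotient of $H^0_\cH(T_p)$. By the support property, $w(Q)\le-c$ uniformly in $p$ and $Q$. As $\eta(Q)$ and $\rho(Q)$ are bounded above, the phases of all such $Q$ tend uniformly to $1$ as $s\to\infty$.
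\end{proof}

\begin{prop}\label{narrow}
If $\fT\subset\cP((0,1))$, then $T_g$ is stable at some point of the leaf of $\sigma$.
\end{prop}
\begin{proof}
Let $M_1,\dots,M_k$ be the HN factors of $T_g$, in order of decreasing phase. The sum $\sum\|[M_j]\|$ takes finitely many values below any bound. Among the points of the leaf whose non-integral phases are general, choose $\sigma$ minimizing it. Since $[T_g]$ is primitive, it suffices to exclude $k\ge2$.

\medskip
\emph{Step 1: choice of a gap.} Call $j$ \emph{blocked} if $\bar M_j$ and $\bar M_{j+1}$ are nonzero and semistable with $\vt(\bar M_{j+1})\le\vt(\bar M_j)$. Not every $j$ is blocked, since $\bar M_1$ maps nontrivially to $V$, the object $V(-C)[1]$ maps nontrivially to $\bar M_k$, and $\tau<\tau'+1$. Fix an unblocked $j$, and put $\alpha=\phi(M_{j+1})$, $\beta=\phi(M_j)$.

Apply Proposition \ref{sod} with $\psi$ just below $\beta$ and $\psi'$ just above $\alpha$. Up to duality, we get a window $[a,\beta)$. Moreover $M_j$ is a sum of copies of $E$, and all $A_p$ lie in $\cP(>\beta-1)$. By \eqref{rep} and the genericity of $\det F_g$, the phase $\vt_0$ of $\bar E$ lies in $(\theta-1,\theta)$.

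We use \eqref{rep} on both sides. A stable $N\in\cD_1$ of phase $\le\beta$ has $\bar N<\theta$. Either $\bar N\le\theta-1$, or $\Hom(A_g,N)\ne0$ and $N=E$. So $\bar N\le\vt_0$. A stable $N\in\cD_2$ of phase $\ge\alpha$ has $\bar N>\theta-1$. Either $\bar N\ge\theta$, or $\Hom(N,B_g)\ne0$ and, by Lemma \ref{top}, $\bar N$ is stable and $M_{j+1}$ is a sum of copies of $N$. As $j$ is unblocked, $\bar N\ge\vt_1$ for a fixed $\vt_1\in(\vt_0,\theta]$.

Choose stable objects with $\vt_0<\vt(U')<\vt(U)<\vt_1$. The functor $N\mapsto\Hom(\bar N,U)$ on $\cD_2$ is represented by an object of $\cD_2$, which has $\phi^+<\alpha$ by the above. So for small $\kappa>0$, every $N\in\cD_2\cap\cP(>\alpha-\kappa)$ satisfies $\Hom(\bar N,U)=0$ and $\bar N>\theta-1$, whence $\bar N\ge\vt(U)$. In the same way, $N\in\cD_1\cap\cP(<\beta+\kappa)$ implies $\bar N\le\vt(U')$. By \eqref{cy},
\begin{equation}\label{van}
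\Hom\big(\cD_2\cap\cP(>\alpha-\kappa),\ \cD_1\cap\cP(<\beta+\kappa)\big)=0.
\end{equation}

\emph{Step 2: closing the gap.} For $\lambda\gg0$, put
\[\rho'(N)=\lambda\rho^\beta(N_1)+\rho^\alpha(N_2).\]
The projections are exact on $\cG=\cP([\beta-1,\beta))$. Fix $0<\e<\min(\alpha-\kappa,1-\beta)$. For $N\in\cG$, let $N_1^+=(N_1)_{\ge\beta-1+\kappa}$ and $N_2^+=(N_2)_{>\alpha-\kappa}$. By \eqref{van}, $\Ext^1(N_2^+,N_1/N_1^+)=0$. So $N$ has a subobject $N^+$ that is an extension of $N_2^+$ by $N_1^+$. Therefore
\[c\,m(N_2^+)\le-\rho^\e(N_2^+)=\rho^\e(N_1^+)-\rho^\e(N^+)\le c'\rho^\beta(N_1)+m(N_{>\e}).\]
Also $\rho^\alpha(N_2)\ge c\,m(N_2/N_2^+)-m(N_2^+)$. For large $\lambda$ we conclude that
\begin{equation}\label{est}
\rho'(N)\ge\rho^\beta(N_1)+c\,m(N_2)-c'm(N_{>\e})\qquad(N\in\cG),
\end{equation}
with $c,c'$ independent of $\lambda$. In particular $\rho'\ge c\rho^\beta$ on $\cP([\beta-1,\e])$, so $\rho'\in\Phi(\sigma)$. Let $\sigma'$ be the corresponding point of the leaf.

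\medskip
\emph{Step 3: every $\sigma$-stable factor $M$ of $T_g$ is $\sigma'$-stable.} Let $\gamma=\phi(M)$, $\mu=\rho'(M)/\eta(M)$ and $h=\rho'-\mu\eta$. On the component $\cD_i$ containing $M$, the form $h$ is a positive multiple of $\rho^\gamma$. We must show $h(M')>0$ for $0\ne M'\subsetneq M$ in $\cH$.

Suppose $\gamma\le\alpha$, so that $\mu\ge0$. In $\cG$, the map $M'\to M$ has nonzero image $I\in\cD_2\cap\cP((0,\gamma])$ and kernel $K\in\cP([\beta-1,0])$. Then
\[h(M')=h(I)+\rho'(K)-\mu\eta(K),\]
and all three terms are nonnegative. If all vanish, then $I=M$, so $K\ne0$ and $M/M'=K[1]$. By \eqref{est}, $K\in\cD_1\cap\cP(\beta-1)$, and then $\mu=0$ and $\gamma=\alpha$. The nonzero map $M\to K[1]$ contradicts \eqref{van}.

If $\gamma=\beta$, then $h(M')=\rho'((M/M')[-1])>0$ by \eqref{est}.

If $\gamma>\beta$, then $M'_{\ge\beta}$ is a proper subobject of $M$ in $\cG[1]$. It lies in $\cD_1$, so $h$ is positive on it unless it vanishes. For $J=M'_{<\beta}$, estimate \eqref{est} gives $h(J)\ge(-\mu-c')\eta(J)$. Since $-\mu\to\infty$ with $\lambda$, we get $h(M')>0$.

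\medskip
\emph{Step 4: crossing the wall.} The $\sigma'$-HN filtration of $T_g$ is thus the old one with $M_j$ and $M_{j+1}$ merged. Move to a nearby very general point $\sigma''$ of the leaf at which their order is reversed. By (F3), the merged factor breaks into factors with classes in $\R_{\ge0}[M_j]+\R_{\ge0}[M_{j+1}]$, and the other factors persist. By minimality and the strict triangle inequality, each new class lies on one of the two rays. So the new factors are $M_{j+1},M_j$, in this order.

Proposition \ref{sod} for $\sigma''$ now gives $\RHom(M_{j+1},M_j)=0$. We already have $\RHom(M_j,M_{j+1})=0$, so $\RHom(\bar E,\bar M_{j+1})=0$ by \eqref{cy}. But $\bar M_{j+1}\ge\vt_1$ maps nontrivially to $F_g$. It therefore has a summand of phase in $[\vt_1,\theta]\subset(\vt_0,\vt_0+1)$, a contradiction.
\end{proof}

Let $\fA=\{\iota_*L\}$ and $\fB=\{\iota_*L(C)\}$, where $L$ runs over $\Pic^0C$.

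\begin{cor}\label{sep}
Every map from a sphere to $\Stab(X)$ is homotopic to one whose values satisfy $\phi^+(\fA)<0<\phi^-(\fB)$.
\end{cor}
\begin{proof}
After a rotation, $\fT\subset\cP((0,n+1))$ on the whole sphere for some $n$. Proposition \ref{wide}, Lemma \ref{homotopy} and further rotations reduce $n$ to $0$.

At the point given by Proposition \ref{narrow}, let $N$ be stable of phase $\ge\phi(T_g)$. Then $\bar N>\tau-1$. If $\Hom(\bar N,L)\ne0$, then $\bar N$ has a summand of phase in $(\tau-1,\frac12]$. So $N$ maps nontrivially to $T_g$, and hence equals it. This is impossible, because $\bar T_g$ has phases $\tau$ and $\tau'+1$. Thus $\phi^+(\fA)<\phi(T_g)$, and dually $\phi(T_g)<\phi^-(\fB)$. Apply Lemma \ref{homotopy} and rotate.
\end{proof}

\subsection{The large volume region}
Let $\cU_0$ be the set of $\sigma$ with $Z(\delta)=-1$ for which $\cO_x$ is stable of phase $1$ for all $x\in C$. It is open in the slice $Z(\delta)=-1$. On it we write
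\[Z=-\ch_2+(\xi+i\omega)\cdot c_1+z\rk,\qquad \xi,\omega\in\mathrm{NS}(X)_\R,\quad z\in\C.\]
For $\sigma\in\cU_0$, adjunction and \eqref{adj} give
\begin{equation}\label{pts}
N\in\cP(>1)\Rightarrow\bar N>1,\qquad N\in\cP(<1)\Rightarrow\bar N<2.
\end{equation}
Both conclusions hold for stable objects of phase $1$ other than the $\cO_x$ with $x\in C$.

Put $\Delta=c_1^2-2\rk\ch_2$, so that $\chi(v,v)=\rk(v)^2-\Delta(v)$. Consider the following conditions.
\begin{itemize}
\item[(V1)] $\omega\cdot C>0$ and $(\omega\cdot C)^2<(d+1)\omega^2$.
\item[(V2)] Every real class with $\rk>0$, $\eta=0$ and $\Delta\ge0$ has $\rho>0$.
\end{itemize}
Given (V1), the Hodge index theorem shows that (V2) asks $\Re z$ to exceed a continuous function of $(\xi,\omega,\Im z)$. Condition (V1) also implies $\omega\cdot D\ne0$ for every divisor with $D^2=-1$. Indeed, $C\cdot D$ is odd, so $C+(C\cdot D)D$ has square at least $d+1$, and $\omega\cdot D=0$ would violate the Hodge inequality.

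\begin{prop}\label{large}
Every map from a sphere to $\Stab(X)$ is homotopic to a map into the subset $\cU\subset\cU_0$ defined by \textup{(V1)} and \textup{(V2)}.
\end{prop}
\begin{proof}
Start from Corollary \ref{sep}. For small $\e$, objects of $\cP(>-\e)$ have $\bar N>\frac12$, and objects of $\cP(<\e)$ have $\bar N<\frac32$. So $\rho+t\,C\cdot c_1\in\Phi(\sigma)$ for $t\ge0$, and $\cO_x\in\cP((0,1))$ for $x\in C$.

Let $0\to A\to\cO_x\to B\to0$ be exact in $\cH$, with $A,B\ne0$. No skyscraper of $C$ maps to $A$ or receives a map from $B$. Hence $\frac12<\bar A<2$ and $1<\bar B<\frac52$. So $H^0(\bar A)$ is nonzero of positive degree, and $H^{-1}(\bar A)$ is torsion free. Consider the exact sequence
\[0\to H^{-2}(\bar B)\to H^{-1}(\bar A)\to\cO_x.\]
Its first term is zero or has negative degree, so $\deg H^{-1}(\bar A)\le0$. Thus $C\cdot c_1(A)\ge1$. Consequently all $\cO_x$ with $x\in C$ become stable for $t\gg0$, uniformly on the sphere. Normalizing by $\widetilde{\mathrm{GL}}{}^+(2,\R)$, we reach $\cU_0$ with $\omega=C+O(1/t)$, so (V1) holds.

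To obtain (V2), it suffices to show that $\rho+t\rk\in\Phi(\sigma)$ for $\sigma\in\cU_0$ and $t\ge0$. This follows if $s\rk\le|\eta|$, for some $s>0$, on stable objects $N$ of phase near $1$. At phase $1$ we have $\rk\le0$ by \eqref{pts}.

Let the phase be just below $1$. Let $\sigma'\in\cU_0$ have central charge $Z-is\rk$, with $s$ small and fixed, and let $N'$ be the part of $N$ of $\sigma'$-phase $>1$. Then $N'\in\cP((0,1))$, so $1<\bar N'<2$ and $\rk N'\le0$. Hence $\eta(N')=\eta'(N')+s\rk N'\le0$, which forces $N'=0$. So $\eta'(N)\ge0$, as required. For phases just above $1$, argue symmetrically with $Z+is\rk$.
\end{proof}

The curves disjoint from $C$ are the $(-2)$-curves. They form disjoint ADE configurations $R_j$, with categories $\cK_j$. We now rotate $\cS_j=\cS_j^0$ and $\mathsf M_j$ so that $Z(\delta)=-1$.

\begin{lemma}\label{restrict}
The pairs $(\cH\cap\cK_j,Z)$ define a continuous map $\cU_0\to\prod\cS_j$.
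\end{lemma}
\begin{proof}
Suppose $\bar N=0$. Then $N_{\le1}$ and $N_{>1}[1]$ have isomorphic restrictions to $C$, and these vanish by \eqref{pts}. So the t-structure restricts to each $\cK_j$. It also restricts to the objects supported at any point $x\notin C\cup\bigcup R_j$. There its heart must be a shift of the sheaves, and the shift is trivial by (F2). Thus $\cO_x\in\cP(1)$ for such $x$.

The subobjects of a fixed object with $\rho$ bounded above have finitely many classes, so $Z$ has the HN property on $\cH\cap\cK_j$ \cite{Bay}. The stable classes are real roots or multiples of $\delta$, which gives the support property. By Theorem \ref{local}, the resulting stability condition $(Z,\cQ)$ lies in $\cS_j[2k]$ for some $k$.

For continuity, let $S$ be one of the finitely many simple objects of $\cQ((\frac12,\frac32])$, and let $\sigma'$ be close to $\sigma$. Then $S\in\cP'(>0)$. By (F3), the part of $S$ in $\cP'(>2)$ lies in $\cP(2)\cap\cK_j=\cQ(2)$, so it vanishes. Hence $\cH'\cap\cK_j$ is a tilt of $\cQ((\frac12,\frac32])$. So is the heart of the small deformation of $(Z,\cQ)$ with central charge $Z'$. Two stability conditions with equal central charges whose hearts are tilts of a common heart coincide \cite[Lemma 8.11]{BMS}. This proves continuity.

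To find $k$, we may take $\omega$ nonzero on all roots. By (K3), after applying spherical twists we have $\cO_x\in\cP(1+2k)$ for $x\in R_j$. So $k=0$ by (F2).
\end{proof}

\subsection{Main result}
\begin{prop}\label{cover}
The space $\cU$ is contractible.
\end{prop}
\begin{proof}
Let $\cV$ be the set of central charges with $Z(\delta)=-1$ that satisfy (V1) and (V2) and restrict into $\prod\mathsf M_j$. It is the product of $\prod\mathsf M_j$ with a Euclidean space. We first show that $\cU\to\cV$ is a covering.

Let $N$ be stable at a point of $\cU_0$. If $\bar N\ne0$ and $N$ is not a shifted skyscraper, then Corollary \ref{spread} and \eqref{pts} give $\Hom^{<0}(\bar N,\bar N)=0$. By \eqref{cy}, $\Ext^{\ge2}(N,N)=0$. So in all cases either $\chi(N,N)\le1$, or $\bar N=0$ and $[N]$ is a real root of some $\cK_j$.

For $Z\in\cV$, the form $\chi(v,v)$ is positive definite on $\ker Z$, by (V1) and (V2). The kernel contains no real root. Nor does it contain an integral class with $\chi(v,v)=1$, since such a class has either $\rk\ne0$ and $\Delta\ge0$, or $\rk=0$ and $c_1^2=-1$. So the support constant on $\cU$ is bounded over compact subsets of $\cV$.

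By (F4), it remains to check that a limit of points of $\cU$ with $Z\in\cV$ lies in $\cU$. At such a limit, $\cO_x$ is semistable for $x\in C$, and its stable factors are of the two kinds above. They have $\rk\le0$ by (V2), hence $\rk=0$. At least one of them has $\bar N\ne0$. It satisfies $\omega\cdot c_1=0$ and $c_1^2\ge-1$, so $c_1=0$. Its mass is therefore at least $1$, and it equals $\cO_x$. This proves the covering property.

By Lemma \ref{restrict}, we get a map of coverings
\[\cU\longrightarrow\cV\times_{\prod\mathsf M_j}\textstyle\prod\cS_j.\]
The target is contractible by Theorem \ref{local}. The source is nonempty by Proposition \ref{large}, since $\Stab(X)\neq\emptyset$. Consider a point of the target at which all the hearts consist of sheaves and $\omega$ vanishes on no root. Over it, every skyscraper of $X$ lies in $\cP(1)$, and is stable by the numerical argument just given. A stability condition for which all skyscrapers are stable of phase $1$ is determined by $Z$ (\cite[\S10]{Bri08}, \cite{Del}). So the map has degree one.
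\end{proof}

\begin{theorem}\label{main}
For every weak del Pezzo surface $X$, the space $\Stab(X)$ is contractible.
\end{theorem}
\begin{proof}
By Propositions \ref{large} and \ref{cover}, every map $S^n\to\Stab(X)$ with $n\ge0$ is homotopic to a constant map. A nonempty manifold with this property is contractible.
\end{proof}

\begin{thebibliography}{FLLQ}\small
\bibitem[AP]{AP} D. Abramovich, A. Polishchuk, Sheaves of t-structures and valuative criteria for stable complexes, J. Reine Angew. Math. 590 (2006).
\bibitem[Add]{Add} N. Addington, New derived symmetries of some hyperk\"ahler varieties, Algebr. Geom. 3 (2016).
\bibitem[Bay]{Bay} A. Bayer, A short proof of the deformation property of Bridgeland stability conditions, Math. Ann. 375 (2019).
\bibitem[BB]{BB} A. Bayer, T. Bridgeland, Derived automorphism groups of K3 surfaces of Picard rank 1, Duke Math. J. 166 (2017).
\bibitem[BMS]{BMS} A. Bayer, E. Macr\`i, P. Stellari, The space of stability conditions on abelian threefolds, and on some Calabi--Yau threefolds, Invent. Math. 206 (2016).
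\bibitem[BBG]{BBG} P. Bousseau, T. Bridgeland, L. Giovenzana, Boomerangs, elliptic curves and del Pezzo surfaces, arXiv:2612.33046.
\bibitem[BT]{BT} C. Brav, H. Thomas, Braid groups and Kleinian singularities, Math. Ann. 351 (2011).
\bibitem[Bri07]{Bri07} T. Bridgeland, Stability conditions on triangulated categories, Ann. of Math. 166 (2007).
\bibitem[Bri08]{Bri08} T. Bridgeland, Stability conditions on K3 surfaces, Duke Math. J. 141 (2008).
\bibitem[Bri09]{Bri09} T. Bridgeland, Stability conditions and Kleinian singularities, IMRN (2009).
\bibitem[CP]{CP} J. Collins, A. Polishchuk, Gluing stability conditions, Adv. Theor. Math. Phys. 14 (2010).
\bibitem[Del]{Del} H. Dell, Stability conditions on free abelian quotients, \'Epijournal G\'eom. Alg\'ebrique (2025).
\bibitem[DV]{DV} U. Dutta, N. Vilches, Contractibility of stability manifolds of surfaces fibered over curves of positive genus, arXiv:2612.23461.
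\bibitem[FLLQ]{FLLQ} Y.-W. Fan, C. Li, W. Liu, Y. Qiu, Contractibility of space of stability conditions on the projective plane via global dimension function, arXiv:2001.11984.
\bibitem[FLZ]{FLZ} L. Fu, C. Li, X. Zhao, Stability manifolds of varieties with finite Albanese morphisms, Trans. AMS 375 (2022).
\bibitem[HW]{HW} W. Hara, M. Wemyss, Spherical objects in dimensions two and three, arXiv:2205.11552.
\bibitem[HP]{HP} L. Hille, M. Perling, Tilting bundles on rational surfaces and quasi-hereditary algebras, Ann. Inst. Fourier 64 (2014).
\bibitem[Ike]{Ike} A. Ikeda, Mass growth of objects and categorical entropy, Nagoya Math. J. 244 (2021).
\bibitem[IUU]{IUU} A. Ishii, K. Ueda, H. Uehara, Stability conditions on $A_n$-singularities, J. Differential Geom. 84 (2010).
\bibitem[Kuz]{Kuz} A. Kuznetsov, Base change for semiorthogonal decompositions, Compos. Math. 147 (2011).
\bibitem[Li17]{Li17} C. Li, The space of stability conditions on the projective plane, Selecta Math. 23 (2017), arXiv:1611.02087.
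\bibitem[Li25]{Li25} C. Li, A real reduction of stability conditions, arXiv preprint (2025).
\bibitem[Nor]{Nor} A. Nordskova, Disconnected $\Stab(X)$ and infinitely many braid group orbits, arXiv:2607.25391.
\bibitem[Ouc]{Ouc} G. Ouchi, Connected components of spaces of stability conditions on twisted K3 surfaces, arXiv:2612.44494.
\bibitem[PS]{PS} G. Paolini, M. Salvetti, Proof of the $K(\pi,1)$ conjecture for affine Artin groups, Invent. Math. 224 (2021).
\bibitem[Pir]{Pir} D. Pirozhkov, Admissible subcategories of del Pezzo surfaces, Adv. Math. 424 (2023).
\bibitem[Rek]{Rek} N. Rekuski, Contractibility of the geometric stability manifold of a surface, arXiv:2310.10499.
\bibitem[Ric]{Ric} J. Rickard, Equivalences of derived categories for symmetric algebras, J. Algebra 257 (2002).
\bibitem[Shi]{Shi} P. Shimpi, Torsion pairs and 3-fold flops, arXiv preprint (2025).
\bibitem[VdB]{VdB} M. Van den Bergh, Three-dimensional flops and noncommutative rings, Duke Math. J. 122 (2004).
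\end{thebibliography}
\end{document}
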